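\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\Cen{\mathcal Z}
\def\pa{\partial}
\def\wt{\widetilde}
\def\la{\langle}
\def\ra{\rangle}
\def\Im{\operatorname{Im}}
\def\hol{\operatorname{hol}}
\def\tr{\operatorname{tr}}
\def\one{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Curved analogues in CR geometry]%
{Existence of curved analogues of linear and nonlinear
invariant operators in CR geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
This article constructs curved analogues for the invariant differential
operators of CR geometry, with no restriction on the order or on the
dimension. The sphere $S\subset\C^N$, $N\ge2$, is a homogeneous space
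$G/H$ of $G=SU(N,1)$. A representation of $H$ defines a vector bundle on
$S$, and also on each strictly pseudoconvex CR manifold of dimension
$2N-1$; CR structures are always assumed to be integrable. A curved
analogue of a $G$-invariant operator on $S$ is a CR invariant operator,
given by one formula on all these manifolds, that reduces to the given
operator on $S$. The simplest example is the sublaplacian with its scalar
curvature term. We prove that a curved analogue exists for

\smallskip

(a) every invariant linear differential operator between irreducible
bundles;

\smallskip

(b) every invariant differential operator, linear or polynomial, with any
number of arguments and with values in any homogeneous bundle, whose
arguments are sections of non-exceptional irreducible bundles.

\smallskip

\noindent
Here an irreducible representation of $H$ is called exceptional if it is a
quotient of a nontrivial irreducible finite dimensional representation of
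$G$. The density bundle $\E(w,w')$ is exceptional only when $w$ and $w'$
are nonnegative integers, not both zero. In particular, (b) applies to all
operators on functions. There are no exceptions in (a).

The corresponding problem in conformal geometry has a different answer.
Eastwood and Slov\'ak \cite{ES} found curved analogues for the linear
operators between irreducible bundles, apart from one family in even
dimensions $n$. That family contains the powers $\Delta^k$, $k>n/2$, of the
Laplacian, and these have no curved analogues, by Graham \cite{G} for
$(n,k)=(4,3)$ and Gover-Hirachi \cite{GH} in general. Thus the order at
which the construction of \cite{GJMS} stops, because the ambient metric
becomes ambiguous, is a true limit.

The ambient metric of a CR manifold \cite{F1} is also ambiguous from a
finite order on. It gives powers $\Delta_b^k$ of the sublaplacian for
$k\le N$, the last of which, $P_N$, governs the CR $Q$-curvature of
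Fefferman-Hirachi \cite{FH}. Gover and Graham \cite{GG} obtained the higher
powers on $\E(w,w')$ unless $w$ and $w'$ are both nonnegative integers, and
for all weights when $N=2$. The weight $(1,1)$ was treated in all
dimensions in \cite{HMM}, and Marugame \cite{M} has recently constructed an
ambient metric without ambiguity for $N=2$. For tensor bundles, the general
result available is that of \v Cap-Slov\'ak-Sou\v cek \cite{CSS} and
Calderbank-Diemer \cite{CD}, which gives curved versions of the operators
in the Bernstein-Gelfand-Gelfand sequences. Nonlinear invariant operators on
the sphere were studied in \cite{EG} and \cite{H2}. In \cite{GH} it is asked
whether the restriction in \cite{GG} is sharp, and the existence problem
for the other CR operators is raised. Statement (a) settles both questions
for irreducible bundles.

Our approach uses the ambient metric only in the range where it is well
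defined. In \S2, we take the unitary part of the Jacobian matrix of
K\"ahler normal coordinates. This identifies the frame bundle of a CR
manifold with $G$, formally along a fiber, and allows us to transplant any
operator from $S$. The key observation is that the ambiguity of this
identification starts at order $2N$, and that its leading term is CR
pluriharmonic. It therefore affects neither the operators of order less
than $2N$ nor $P_N$, even when they are coupled to a representation of $G$.

In \S3, we show that these operators suffice. The center of the enveloping
algebra is generated by operators of order at most $N+1$, so all of its
generators can be transplanted. With their help, we reduce an operator of
any order to the cases of \S2. The method of reduction comes from the
Jantzen-Zuckerman translation principle \cite{Hu} and its curved version
due to Eastwood-Rice \cite{ER} and Eastwood-Slov\'ak \cite{ES}. The idea of
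splitting a filtered bundle by a curved Casimir operator is taken from
\v Cap-Sou\v cek \cite{CS}, who used the quadratic one. Normal coordinates
on the ambient space have been used in the invariant theory of the Bergman
kernel -- see \cite{F2} and \cite{H1}.

\section{Operators of low order}

\subsection{Ambient metric and CR invariant operators}
We begin with the model. Equip $\C^{N+1}$, with basis $e_0,\dots,e_N$, with
the Hermitian form
$$
 \la a,b\ra=a_0\overline b_N+a_N\overline b_0
 +\sum_{j=1}^{N-1}a_j\overline b_j,
$$
and write $B^*$ for the adjoint of a matrix $B$ with respect to this form.
Let $G$ be its special unitary group, with identity $e$, and let $H$ be the
stabilizer of the line $o=[e_0]$. The group $H$ is connected, and $S=G/H$ is
the space of null lines. We will use the function $\tau=a_N/a_0$ on $S$ near
$o$, and the element $X$ of the Lie algebra of $H$ given by
$$
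 Xa=i\la a,e_0\ra e_0.
$$
It is trace-free and satisfies $X^*=-X$. All modules over $G$ or $H$ will be
complex and finite dimensional. Since $X$ lies in the nilradical, it acts by
zero on irreducible $H$-modules.

Let $M\subset\C^N$ be a strictly pseudoconvex hypersurface. By \cite{F1}, it
has a defining function $u$, positive on the pseudoconvex side, such that
$$
 (-1)^N\det\begin{pmatrix}u&u_j\\ u_{\overline k}&u_{j\overline k}
 \end{pmatrix}=1+O(u^{N+1}),
$$
and $u$ is determined modulo $O(u^{N+2})$. On $\C^*\times\C^N$, near
$\C^*\times M$, we set
$$
 r=-|z_0|^2u(z),\quad Z=z_0\frac{\pa}{\pa z_0},\quad
 \nu=z_0^N\,dz_0\wedge\dots\wedge dz_N.
$$
The ambient metric $\wt g$ is the complex Hessian of $r$. The equation for
$u$ says that $\nu$ has unit length along $\C^*\times M$. We denote by
$\delta_\lambda$ the multiplication of $z_0$ by $\lambda\in\C^*$.

A {\em frame} is a pair $f=(q,\epsilon)$, where $q\in\C^*\times M$ and
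$\epsilon:\C^{N+1}\to T^{1,0}_q$ is an isometry for $\wt g$ such that
$\epsilon e_0=Z$ and $\nu(\epsilon e_0,\dots,\epsilon e_N)=1$. The frames
form a principal $H$-bundle $\F\to M$, with the action
$$
 (q,\epsilon)\,p=\big(\delta_\lambda q,\
 \lambda^{-1}(\delta_\lambda)_*\,\epsilon\, p\big)
 \quad\text{when }pe_0=\lambda e_0.
$$
This is the ambient form of the Cartan bundle, and it does not depend on the
choice of $u$. A biholomorphism $\Phi$ lifts locally to the map
$(z_0,z)\mapsto(z_0(\det\Phi')^{-1/(N+1)},\Phi(z))$. The lift preserves
$\nu$, and $r$ modulo $O(r^{N+2})$, and so induces an isomorphism of frame
bundles. For the sphere, the ambient space is $\C^{N+1}$ with
$r=\la a,a\ra$, and $g\mapsto(ge_0,g)$ identifies $G$ with $\F$.

An $H$-module $E$ defines a bundle on $M$, whose sections are the maps
$s:\F\to E$ with $s(fp)=p^{-1}s(f)$. The irreducible modules give the
weighted irreducible tensor bundles of the holomorphic tangent bundle, and
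the $G$-modules give the tractor bundles. The densities $\E(w,w')$, where
$w-w'\in\Z$, are the functions with
$s(fp)=\lambda^w\overline\lambda{}^{w'}s(f)$. We write $\Gamma(E)$ for the
space of sections over $S$. By an {\em invariant operator} we mean a
differential operator on $S$ that commutes with $G$; it is linear unless
stated otherwise.

A {\em curved analogue} of an invariant operator $D$ is a family of
differential operators $D_M$ such that

\smallskip

(1) $D_S=D$;

(2) $D_M$ commutes with the isomorphisms of frame bundles induced by local
biholomorphisms;

(3) in Moser's normal coordinates \cite{CM}, each Taylor coefficient of
$D_Ms$ is a universal polynomial in those of $s$ and of the equation of $M$.

\smallskip

\noindent
In (3), sections are written in the frames obtained by orthonormalizing the
coordinate vector fields. If $D$ is linear, we require $D_M$ to be linear.
These conditions are preserved by composition. They concern only finite
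jets, and an abstract CR manifold can be embedded to infinite order at each
point. Hence $D_M$ is defined and invariant on all strictly pseudoconvex CR
manifolds with an $(N+1)^{\text{st}}$ root of the canonical bundle; such a
root always exists locally.

We count orders non-isotropically. At a point $x$ of a CR manifold, let $I^1$
be the ideal of functions vanishing at $x$. Let $I^2\subset I^1$ consist of
those whose differential at $x$ vanishes on the contact plane, and let
$I^k$ be the sum of the products $(I^1)^i(I^2)^j$ with $i+2j\ge k$. On $S$ we
take $x=o$; note that $\tau\in I^2$. The {\em order} of an invariant
operator $D$ is the least $k\ge0$ such that $Ds(e)=0$ for all
$s\in I^{k+1}\Gamma(E)$.

\subsection{Comparison with the sphere}
Fix a frame $f=(q,\epsilon)$ with $q=(q_0,x)$. In this subsection, functions
on the ambient space are homogeneous in $z_0$ and are replaced by their
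Taylor series in $z$ at $x$. We write $O(k)$ for terms vanishing to order
$k$ at $x$ in the usual sense. Let $\hol\varphi$ be the series obtained from
$\varphi$ by setting $\overline z=\overline x$ and
$\overline z_0=\overline q_0$. The map $\hol$ is a ring homomorphism and does
not depend on the holomorphic coordinates. We define a formal holomorphic map
$\zeta=\zeta_f$ into $\C^{N+1}$, homogeneous of degree one, by
\begin{equation}\label{def-zeta}
 \la\zeta,v\ra=\hol(\overline\xi\,r),\qquad v\in\C^{N+1},
\end{equation}
where $\xi$ is any dilation invariant holomorphic vector field with
$\xi_q=\epsilon v$. Differentiating at $q$ gives $d\zeta_q=\epsilon^{-1}$,
and so $\zeta(q)=d\zeta_q(Z)=e_0$. Taking $\xi=Z$, we also get
$$
 \zeta_N=\la\zeta,e_0\ra=\hol r.
$$
If $f$ is replaced by $fp$, the field $\xi$ for $v$ becomes $\lambda^{-1}$
times the old field for $pv$, while $\overline q_0$ is multiplied by
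$\overline\lambda$. Therefore $\zeta_{fp}=p^{-1}\zeta_f$.

For a second frame $f'=(q',\epsilon')$, consider the matrix
$$
 B_f(f')=(d\zeta_f)_{q'}\circ\epsilon'.
$$
We have $B_f(f)=1$ and $B_{fp}(f'p')=p^{-1}B_f(f')\,p'$. In general $B_f$
does not take values in $G$, and we correct it by the polar decomposition.
For a matrix $B$ close to $G$, set
$$
 \Pi(B)=(\det U)^{-1/(N+1)}\,U,\quad\text{where}\quad U=(BB^*)^{-1/2}B
$$
and both roots are given by the binomial series. Then $\Pi(B)\in G$,
$\Pi(1)=1$ and $\Pi(gBg')=g\Pi(B)g'$ for $g,g'\in G$. We define
$$
 \Psi_f=\Pi\circ B_f.
$$
It is a formal map $\F\to G$ along the fiber over $x$, and satisfies
\begin{equation}\label{equivariance}
 \Psi_f(f)=e,\qquad \Psi_{fp}(f'p')=p^{-1}\Psi_f(f')\,p'.
\end{equation}
For the sphere, $\zeta_g=g^{-1}a$ and $\Psi_g(g')=g^{-1}g'$.

\begin{lemma}\label{lem-iso}
The map $\Psi_f$ is a formal isomorphism of principal bundles. The underlying
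map $\psi:(M,x)\to(S,o)$ preserves the ideals $I^k$, and
$\psi^*\tau=\zeta_N/\zeta_0+O(3)$.
\end{lemma}

{\em Proof.}
Use $\zeta$ as coordinates and write $r=\la\zeta,\zeta\ra+R$. By
\eqref{def-zeta}, $\hol(\pa R/\pa\overline\zeta_j)=0$ for all $j$, and then
$\hol R=0$ by homogeneity. Since $R$ is real, each term of its expansion at
$e_0$ has degree at least two both in $\zeta-e_0$ and in its conjugate.

Let $h$ be the matrix of $\wt g$ in these coordinates, so that
$\wt g(a,b)=\la ha,b\ra$. Then $h=1+O(2)$. By Euler's identity, the
components of $(h-1)\zeta$ are the derivatives
$\pa R/\pa\overline\zeta_j=O(3)$. Hence $h^{1/2}\zeta=\zeta+O(3)$. On the
other hand, $B=B_f(f')$ satisfies $B^*hB=1$ and $Be_0=\zeta$. It follows that
$(BB^*)^{-1}=h$, and that $\Psi_f(f')e_0$ is a multiple of $h^{1/2}\zeta$.

Thus $\psi$ agrees modulo $O(3)$ with the restriction to $M$ of the formal
biholomorphism $[\zeta]$. In particular, its differential at $x$ is an
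isomorphism preserving the contact planes. The lemma follows from this and
\eqref{equivariance}.
\qed

\medskip

A section $s$ of the bundle defined by $E$ on $M$ now gives a formal section
on $S$ at $o$:
$$
 s_f=s\circ\Psi_f^{-1}.
$$
We next find how it depends on the choice of $u$.

\begin{lemma}\label{lem-ambiguity}
Let $s'_f$ be defined by another choice of $u$. Then there is a real constant
$c$ such that
$$
 s'_f\equiv s_f+c\,\Im(\tau^N)\,t \mod I^{2N+1},
$$
where $t$ is any section with $t(e)=X\cdot s(f)$.
\end{lemma}

{\em Proof.}
The new potential is $r'=r+b\,r^{N+2}$ with $b$ real. Since
$\hol r=\zeta_N$, formula \eqref{def-zeta} gives
$$
 \zeta'=\zeta+(N+2)(\hol b)\,\zeta_N^{N+1}\,\zeta+O(\zeta_N^{N+2}),
$$
and hence
$$
 d\zeta'=d\zeta+(N+1)(N+2)(\hol b)\,\zeta_N^{N}\,\zeta\,d\zeta_N
 +O(\zeta_N^{N+1}).
$$
Restrict everything to a local section $\sigma$ of $\F$ through $f$. By
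Lemma \ref{lem-iso}, $\zeta_N\in I^2$ and $\zeta_N\equiv\psi^*\tau$ modulo
$I^3$. At $f$, the matrix $\zeta\,d\zeta_N\circ\epsilon$ is $-iX$. So, with
$c=(N+1)(N+2)b(q)$,
$$
 B'_f\equiv B_f-ic\,(\psi^*\tau)^NX \mod I^{2N+1}.
$$
The differential of $\Pi$ at $1$ sends $Y$ to the trace-free part of
$(Y-Y^*)/2$. Setting $\kappa=c\,\Im(\psi^*\tau)^N\in I^{2N}$, we obtain
$$
 \Psi'_f\equiv\Psi_f+\kappa X\equiv\Psi_f\exp(\kappa X)\mod I^{2N+1}.
$$
Therefore
$s_f(\Psi_f\sigma)=s'_f(\Psi'_f\sigma)\equiv
\exp(-\kappa X)\,s'_f(\Psi_f\sigma)$, which is the claim.
\qed

\subsection{Transplanting operators}
If $W$ is a $G$-module, we identify $\Gamma(E)\otimes W$ with
$\Gamma(E\otimes W)$ by sending $s\otimes v$ to the section
$g\mapsto s(g)\otimes g^{-1}v$. An invariant operator
$D:\Gamma(E)\to\Gamma(F)$ then gives an invariant operator of the same order,
$$
 D\otimes1_W:\Gamma(E\otimes W)\to\Gamma(F\otimes W).
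$$

\begin{proposition}\label{prop-low}
Let $D:\Gamma(E)\to\Gamma(F)$ be an invariant operator of order at most $2N$.
Then
$$
 (D^\sharp s)(f)=(Ds_f)(e)
$$
defines a curved analogue of $D$ in each of the following cases:

{\rm (i)} the order of $D$ is less than $2N$;

{\rm (ii)} $E$ is irreducible;

{\rm (iii)} $D=D_0\otimes1_W$, where $D_0$ maps functions to sections of an
irreducible bundle.
\end{proposition}

{\em Proof.}
By \eqref{equivariance}, $s_{fp}(g)=s_f(pg)$. The invariance of $D$ gives
$$
 (D^\sharp s)(fp)=(Ds_f)(p)=p^{-1}(D^\sharp s)(f),
$$
so that $D^\sharp s$ is a section. On the sphere we have $s_g(g')=s(gg')$,
and so $D^\sharp=D$.

We show that $D^\sharp$ is independent of $u$. By Lemma
\ref{lem-ambiguity}, this is clear in case (i), and also in case (ii), where
$X$ acts by zero on $E$. In case (iii), it suffices to show that $D_0\tau^N$
and $D_0\overline\tau^N$ vanish at $e$. The map
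$\varphi\mapsto D_0\varphi(e)$ is $H$-equivariant and $X$ acts by zero on its
target. Hence it annihilates the derivative of any function along the flow of
$X$. This flow sends $\tau$ to $\tau/(1+it\tau)$ at time $t$, so the
derivative of $\tau^{N-1}$ is $-i(N-1)\tau^N$. As $N\ge2$, we get
$D_0\tau^N(e)=0$, and in the same way $D_0\overline\tau^N(e)=0$.

The construction uses only $r$, $\nu$, the dilations and the complex
structure; thus (2) of \S2.1 holds. Finally, in normal coordinates the Taylor
coefficients of the $u$ produced by the recursion of \cite{F1} are
polynomials in those of the equation of $M$, and $\wt g$ is the standard form
at the origin. The other steps are differentiation, truncation, binomial
series, and composition and inversion of power series whose linear part at
the origin is fixed. These preserve polynomial dependence, and (3) follows.
\qed

\medskip

For operators of order less than $2N$, the map $D\mapsto D^\sharp$ is linear
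and commutes with composition, on either side, with homomorphisms of
$H$-modules. This has the following consequence. If $D$ maps $\Gamma(E')$
into $\Gamma(F')$, for submodules $E'\subset E$ and $F'\subset F$, then
$D^\sharp$ has the same property.

We call an invariant operator $D$ {\em good} if $D\otimes1_W$ has a curved
analogue for every $G$-module $W$. Compositions of good operators are good,
and so is $D\otimes1_W$ if $D$ is good. By Proposition \ref{prop-low}, all
invariant operators of order less than $2N$ are good.

\section{Operators of arbitrary order}

\subsection{Infinitesimal characters}
We recall some facts on $\mathfrak g=\mathfrak{sl}(N+1,\C)$; see \cite{Hu}.
The element $T=\operatorname{diag}(1,0,\dots,0,-1)$ defines a grading
$\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$, whose
nonnegative part $\mathfrak h$ is the complexified Lie algebra of $H$. The
center $\Cen$ of the enveloping algebra of $\mathfrak g$ is generated by
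elements $C_2,\dots,C_{N+1}$, with $C_k$ of degree $k$. It acts on each
$\Gamma(E)$ by invariant operators, which commute with all other invariant
operators.

Let $E$ be irreducible. Its {\em parameter} $\mu=(\mu_0,\dots,\mu_N)$ is the
sum of the highest weight of $E^*$ and the vector $(N,N-1,\dots,0)$. It is
defined modulo $\C(1,\dots,1)$ and determines $E$. The differences
$\mu_j-\mu_{j+1}$ are positive integers for $1\le j\le N-2$. The module $E$ is
exceptional exactly when it is nontrivial and this holds for all
$0\le j\le N-1$.

The jets of $\Gamma(E)$ at $o$ are dual to the highest weight module induced
from $E^*$. Hence $\Cen$ acts on $\Gamma(E)$ by a character $\chi_E$. By
Harish-Chandra's theorem, $\chi_E=\chi_{E'}$ if and only if the two
parameters, normalized to have the same sum, differ by a permutation. We set
$l(E)=\mu_0-\mu_N$; then $T$ acts on $E$ by $N-l(E)$.

\begin{lemma}\label{lem-order}
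{\rm (i)} The operators $C_2,\dots,C_{N+1}$ have order less than $2N$ on every
$\Gamma(E)$.

{\rm (ii)} The order of a nonzero invariant operator
$\Gamma(E)\to\Gamma(F)$ equals $l(E')-l(F')$ for some composition factors $E'$
of $E$ and $F'$ of $F$.
\end{lemma}

{\em Proof.}
Write $C_k$ as a sum of ordered monomials $yy_-$ of degree at most $k$ and of
total grade zero. Here $y$ is a product of homogeneous elements of
$\mathfrak h$, and $y_-$ is a product of elements of $\mathfrak g_{-1}$ and
$\mathfrak g_{-2}$. If $y_-$ has grade $-m$, then $y$ and $y_-$ each have at
least $m/2$ factors. So $m\le k\le N+1<2N$. Since $\mathfrak g_{-j}$ maps
$I^i\Gamma(E)$ into $I^{i-j}\Gamma(E)$ and $\mathfrak h$ preserves
$I^1\Gamma(E)$, we get (i).

An operator of order $k$ induces a nonzero $H$-homomorphism
$(I^k/I^{k+1})\otimes E\to F$. As $T$ acts on $I^k/I^{k+1}$ by $k$, (ii)
follows by comparing eigenvalues.
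\qed

\medskip

In particular, for irreducible $E$, an invariant operator from $\Gamma(E)$ to
itself has order zero, and is therefore a scalar.

We say that a composition factor $E$ of a module $F$ is {\em isolated} if no
other term of a composition series has the character $\chi_E$.

\begin{lemma}\label{lem-split}
If $E$ is isolated in $F$, there are invariant operators
$\alpha:\Gamma(E)\to\Gamma(F)$ and $\beta:\Gamma(F)\to\Gamma(E)$ such that
$\beta\alpha=1$ and $\alpha\beta$ is the action of an element $y\in\Cen$ with
$\chi_E(y)=1$.
\end{lemma}

{\em Proof.}
Write $E=F'/F''$ with $F''\subset F'\subset F$. For each of the other
composition factors, choose an element of $\Cen$ on which its character is $0$
and $\chi_E$ is $1$. Taking products, we get $y',y''\in\Cen$ with
$\chi_E(y')=\chi_E(y'')=1$, such that $y'\Gamma(F)\subset\Gamma(F')$ and
$y''\Gamma(F'')=0$. Let $\beta$ be $y'$ followed by the projection to
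$\Gamma(E)$, and let $\alpha$ be the operator induced by $y''$. Then
$\beta\alpha=1$ and $\alpha\beta=y''y'$.
\qed

\medskip

It follows that $\alpha\beta D=D$ for each invariant operator $D$ into
$\Gamma(F)$ on whose source $\Cen$ acts by $\chi_E$. Likewise
$D\alpha\beta=D$ for each invariant operator $D$ on $\Gamma(F)$ on whose
target $\Cen$ acts by $\chi_E$.

\subsection{Parameters without gaps}
A {\em gap} of $\mu$ is a number $\gamma\notin\{\mu_0,\dots,\mu_N\}$ such that
$\mu_i-\gamma$ and $\gamma-\mu_j$ are positive integers for some $i$ and $j$.
There are finitely many gaps. When there are none, two entries of $\mu$ that
differ by an integer differ by at most $N$.

\begin{proposition}\label{prop-nogap}
Let $E$ be an irreducible module whose parameter has no gap, let $F$ be any
$H$-module, and let $D:\Gamma(E)\to\Gamma(F)$ be an invariant operator. Then
$D$ has a curved analogue. Moreover, $D$ is good if $E$ is nontrivial or if
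$F$ is irreducible.
\end{proposition}

{\em Proof.}
Set $m=2N$ if $E$ is trivial and $m=2N-1$ otherwise. We first claim that, for
$k>m$, no composition factor $E'$ of $(I^k/I^{k+1})\otimes E$ has the
character $\chi_E$. The weights of $I^k/I^{k+1}$ are sums of roots. So we can
represent the parameter $\mu'$ of $E'$ in such a way that $\mu'-\mu$ is an
integer vector with sum zero. If $\chi_{E'}=\chi_E$, then $\mu'$ is a
permutation of $\mu$, and
$$
 k=l(E)-l(E')=(\mu_0-\mu'_0)+(\mu'_N-\mu_N)\le N+N.
$$
If $k=2N$, the entries of $\mu$ are $N+1$ consecutive numbers, of which
$\mu_0$ is the largest and $\mu_N$ the smallest. The other entries are
decreasing, so $E$ is trivial. This proves the claim.

Now consider the submodule
$$
 F_0=\{Ds(e): s\in I^{m+1}\Gamma(E)\}\subset F.
$$
The induced operator $\overline D:\Gamma(E)\to\Gamma(F/F_0)$ has order at most
$m$. Take a composition series $F_0\supset F_1\supset\dots\supset F_d=0$, and
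let $\chi_j$ be the character of $F_{j-1}/F_j$. By the claim,
$\chi_j\ne\chi_E$. We can therefore choose a generator $C\in\{C_2,\dots,
C_{N+1}\}$, depending on $j$, on which the two characters differ, and set
$$
 y_j=\frac{C-\chi_j(C)}{\chi_E(C)-\chi_j(C)}.
$$
This operator on $\Gamma(F)$ has order less than $2N$. It maps
$\Gamma(F_{j-1})$ into $\Gamma(F_j)$ and satisfies $y_jD=D$.

Let $W$ be a $G$-module, which we take to be $\C$ if $E$ is trivial. By the
observation following Proposition \ref{prop-low}, the operator
$(y_j\otimes1_W)^\sharp$ maps sections of $F_{j-1}\otimes W$ to sections of
$F_j\otimes W$. Hence the composition
$$
 (y_d\otimes1_W)^\sharp\cdots(y_1\otimes1_W)^\sharp
$$
annihilates the sections of $F_0\otimes W$ on every $M$. It descends to an
operator $Y$ from sections of $(F/F_0)\otimes W$ to sections of $F\otimes W$.
The operator $(\overline D\otimes1_W)^\sharp$ is defined by case (i) or (ii) of
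Proposition \ref{prop-low}. On the sphere,
$Y\circ(\overline D\otimes1_W)^\sharp$ equals
$(y_d\cdots y_1D)\otimes1_W=D\otimes1_W$. It is therefore a curved analogue of
$D\otimes1_W$.

It remains to show that a nonzero $D$ is good when $E$ is trivial and $F$ is
irreducible. In this case $\chi_F=\chi_E$, so that $F_0=0$. Thus $D$ has order
at most $2N$, and case (iii) of Proposition \ref{prop-low} applies.
\qed

\subsection{Translation and the existence theorems}
We remove the gaps one at a time. Let $E$ be irreducible and let $\gamma$ be a
gap of its parameter $\mu$. Set
$$
 A=\{i:\mu_i-\gamma\text{ is a positive integer}\},\qquad
 W={\textstyle\bigwedge}^{|A|}\,\C^{N+1},
$$
and let $\one_A\in\Z^{N+1}$ be the indicator vector of $A$. Subtracting
$\one_A$ from $\mu$ preserves all equalities and inequalities between entries
that differ by integers. It reduces the number of gaps by one.

\begin{lemma}\label{lem-isolated}
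The module $E\otimes W$ has an isolated composition factor $E_1$ with
parameter $\mu-\one_A$, and $E$ is an isolated composition factor of
$E_1\otimes W^*$.
\end{lemma}

{\em Proof.}
By Pieri's rule, the parameters of the composition factors of $E\otimes W$ are
those vectors $\mu-\one_{A'}$, $|A'|=|A|$, whose entries with indices
$1,\dots,N-1$ are distinct. Each occurs once, and $\mu-\one_A$ is among them.

Suppose that $\mu-\one_{A'}$ is a permutation of $\mu-\one_A$. Comparing the
sums of the entries that lie in $\gamma+\Z$, we see that $\mu_i\in\gamma+\Z$
for all $i\in A'$. Comparing the sums of squares, we then get
$\sum_{A'}\mu_i=\sum_A\mu_i$. The entries indexed by $A$ are strictly larger
than the other entries in $\gamma+\Z$, and so $A'=A$.

For $E_1\otimes W^*$, the parameters are of the form
$(\mu-\one_A)+\one_{A'}$. The same argument applies, because the entries of
$\mu-\one_A$ indexed by $A$ are still strictly larger than its other entries
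in $\gamma+\Z$.
\qed

\medskip

Let $\alpha$ and $\beta$ be the operators of Lemma \ref{lem-split} for the
factor $E_1$ of $E\otimes W$. The eigenvalues of $T$ on $W$ lie in
$\{-1,0,1\}$. By Lemma \ref{lem-order}, $\alpha$ and $\beta$ have order at most
$2$, and so they are good.

\begin{lemma}\label{lem-translate}
An invariant operator $D:\Gamma(E)\to\Gamma(F)$ is good if
$$
 D'=(D\otimes1_W)\,\alpha:\Gamma(E_1)\to\Gamma(F\otimes W)
$$
is good.
\end{lemma}

{\em Proof.}
Let $\eta:\C\to W\otimes W^*$ and $\tr:W\otimes W^*\to\C$ be the canonical
maps, regarded as operators of order zero. Define
$$
\begin{aligned}
 \iota&=(\beta\otimes1_{W^*})\,\eta:\Gamma(E)\to\Gamma(E_1\otimes W^*),\\
 \pi&=\tr\,(\alpha\otimes1_{W^*}):\Gamma(E_1\otimes W^*)\to\Gamma(E).
\end{aligned}
$$
In dual bases of $W$ and $W^*$, the components of $\iota$ and $\pi$ are those
of $\beta$ and $\alpha$. Hence both are nonzero. Let $\alpha'$ and $\beta'$ be
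the operators of Lemma \ref{lem-split} for the factor $E$ of
$E_1\otimes W^*$. Then $\iota=\alpha'\beta'\iota$ and $\pi=\pi\alpha'\beta'$.
So $\beta'\iota$ and $\pi\alpha'$ are nonzero invariant operators from
$\Gamma(E)$ to itself, that is, nonzero scalars. Therefore
$\pi\iota=(\pi\alpha')(\beta'\iota)$ is a constant $c\ne0$, and
\begin{equation}\label{factorization}
 c\,D=D\pi\iota=\tr\,(D'\otimes1_{W^*})\,(\beta\otimes1_{W^*})\,\eta.
\end{equation}
All the factors on the right are good.
\qed

\medskip

We can now prove (a), together with the linear case of (b).

\begin{theorem}\label{thm-linear}
Let $N\ge2$, let $E$ and $F$ be $H$-modules with $E$ irreducible, and let
$D:\Gamma(E)\to\Gamma(F)$ be an invariant linear differential operator. Then
$D$ has a curved analogue in each of the following cases:

{\rm (i)} $F$ is irreducible;

{\rm (ii)} $E$ is not exceptional.
\end{theorem}

{\em Proof.}
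The trivial module has no gap and is covered by Proposition
\ref{prop-nogap}. So in case (ii) we may assume that $E$ is nontrivial. With
this assumption we show, in both cases, that $D$ is good. We use induction on
the number of gaps of the parameter $\mu$ of $E$, starting from Proposition
\ref{prop-nogap}. Suppose that $\mu$ has a gap $\gamma$. By Lemma
\ref{lem-translate}, it suffices to show that $D'$ is good.

(i) We may assume $D\ne0$. Then $\chi_F=\chi_E$, so the parameter of $F$ is a
permutation of $\mu$. It has the gap $\gamma$, with the same module $W$. Lemma
\ref{lem-isolated} gives an isolated factor $F_1$ of $F\otimes W$ with
$\chi_{F_1}=\chi_{E_1}$. Let $\alpha_F$ and $\beta_F$ be the corresponding
operators. Then
$$
 D'=\alpha_F\,(\beta_FD').
$$
Here $\alpha_F$ is good, and $\beta_FD':\Gamma(E_1)\to\Gamma(F_1)$ is good by
the induction hypothesis.

(ii) The assumption on $E$ says that some difference $\mu_j-\mu_{j+1}$ is not
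a positive integer. This remains true for $\mu-\one_A$. Hence $E_1$ is neither
trivial nor exceptional, and the induction hypothesis applies to $D'$.
\qed

\medskip

Since the target in case (ii) is arbitrary, we may take it to be a jet bundle.
This gives the rest of (b).

\begin{theorem}\label{thm-nonlinear}
Let $N\ge2$. Let $E^1,\dots,E^m$ be non-exceptional irreducible $H$-modules and
let $F$ be any $H$-module. Then every invariant differential operator
$$
 D:\Gamma(E^1)\times\dots\times\Gamma(E^m)\to\Gamma(F)
$$
that is polynomial in the jets of its arguments and their conjugates has a
curved analogue.
\end{theorem}

{\em Proof.}
Let $J^kE=\Gamma(E)/I^{k+1}\Gamma(E)$, which is an $H$-module. Define
$j^k:\Gamma(E)\to\Gamma(J^kE)$ by letting $j^ks(g)$ be the class of the
section $g'\mapsto s(gg')$. This is an invariant linear operator. For large
$k$, evaluation of $D$ at $e$ gives an $H$-equivariant polynomial map
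$\Phi:J^kE^1\times\dots\times J^kE^m\to F$, and by invariance
$$
 D(s_1,\dots,s_m)=\Phi(j^ks_1,\dots,j^ks_m).
$$
By Theorem \ref{thm-linear} (ii), each of these operators $j^k$ has a curved
analogue $j^k_M$. Then $\Phi(j^k_Ms_1,\dots,j^k_Ms_m)$ is a curved analogue of
$D$.
\qed

\subsection{Examples}
We describe what the theorems give in three cases.

Our first example concerns functions, the setting of the operators that carry
$Q$-curvatures in \cite{FH}. The harmonic extension of a function to the
ambient space is obstructed by $P_N$. So complete contractions of its ambient
covariant derivatives give operators only in a bounded range of orders.
Theorem \ref{thm-nonlinear} has no such bound: each invariant polynomial
operator on the functions of $S$ extends to all CR manifolds. The same holds
for the polynomial invariants of densities studied in \cite{EG}, for all
non-exceptional weights.

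Our next example is the family of powers of the sublaplacian. When
$k=N+w+w'$ is a positive integer, the sphere has an invariant operator
$$
 \E(w,w')\to\E(w-k,w'-k)
$$
with the principal part of $\Delta_b^k$ -- see \cite{GG}. Theorem
\ref{thm-linear} (i) gives a curved analogue. It has the same principal part,
since invariance under $\exp(tT)$ forces each term that contains a normal form
coefficient to have order less than $2k$. For the weights left out in
\cite{GG}, the parameter $(N+w,N-1,\dots,1,-w')$ has $w+w'$ gaps. Iterating
\eqref{factorization}, we express the curved operator as $(P_N\otimes1_W)^\sharp$,
for a suitable $G$-module $W$, composed on both sides with operators of order
at most two. By \cite{GH}, these operators cannot be the restrictions of
conformally invariant powers of the Laplacian when $k>N$.

Finally, let $E$ be any exceptional module. Translating $P_N$ on the sphere
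gives an operator of order $2l(E)$ on $\Gamma(E)$, which joins the two ends of
a Bernstein-Gelfand-Gelfand sequence. These operators are the CR counterparts
of the family excluded in \cite{ES}, and by Theorem \ref{thm-linear} (i) all of
them have curved analogues.

\medskip

{\em Remark.}
We have not treated the operators on an exceptional bundle that are nonlinear
or take values in a reducible bundle, except that case (ii) of Proposition
\ref{prop-low}, applied to $j^{2N}$, covers those of order at most $2N$. Note
also that the construction depends on the integrability of the CR structure,
through the K\"ahler potential in \eqref{def-zeta}. We make no claim for
partially integrable structures.

\end{document}
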